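\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A drum with a pipe]{The inverse resonance problem for a drum with a pipe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet Laplacian on a bounded planar domain to which a semi-infinite pipe is attached. We prove that the resonances determine the domain, up to reflection in the axis of the pipe, among all domains having the same shape in some neighborhood of the mouth of the pipe. In particular, uniqueness holds among all domains for which the pipe meets a straight piece of the boundary at right angles. No analyticity, symmetry, convexity or genericity is assumed. We also prove a version in higher dimensions.
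\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $n\ge 2$ and let $Y\subset\R^{n-1}$ be a bounded connected open set with smooth boundary. When $n=2$ we take $Y=(0,\pi)$. We write the points of $\R^n$ as $(x,y)$, $x\in\R$, $y\in\R^{n-1}$, and we call $P=(0,\infty)\times Y$ the \emph{pipe} and $\{0\}\times\overline Y$ its \emph{mouth}. This paper deals with the question of whether the resonances of a cavity which radiates into $P$ determine its shape.

\begin{defn}
A connected open set $\Omega\subset\R^n$ is a drum with pipe $P$ if
\begin{itemize}
\item[(i)] $\Omega\setminus P$ is bounded and $(-3\delta,\infty)\times Y\subset\Omega$ for some $\delta>0$,
\item[(ii)] $\Omega$ does not meet $[0,\infty)\times\partial Y$, but meets $(-\eps,0)\times\partial Y$ for all $\eps>0$,
\item[(iii)] all points of $\partial\Omega$ are regular for the Dirichlet problem.
\end{itemize}
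\end{defn}

Conditions (i) and (ii) say that the pipe opens into a wider cavity, starting at $x=0$. Condition (iii) holds, for instance, for Lipschitz domains. We say that $\Omega$ has a \emph{flat mouth} if it coincides with $\{x<0\}\cup(\R\times Y)$ in some neighborhood of the mouth.

Let $\mu_j$, $j\ge1$, be the eigenvalues of the Dirichlet Laplacian $-\Delta_Y$, and let $\varphi_j$ be real orthonormal eigenfunctions, with $\varphi_1>0$. We assume throughout that
\begin{equation}
\label{eq_simple}
\mu_1<\mu_2<\mu_3<\cdots .
\end{equation}
This is automatic when $n=2$, where $\mu_j=j^2$ and $\varphi_j=\sqrt{2/\pi}\,\sin jy$. The cut-off resolvent of the Dirichlet Laplacian on $\Omega$ continues meromorphically to the Riemann surface
\[
Z=\{\zeta=(\lambda,\kappa_1,\kappa_2,\dots):\ \kappa_j^2=\mu_j-\lambda,\ \Re\kappa_j>0\text{ for all large }j\},
\]
see \cite{Guillope}, \cite{Christiansen_2002}, \cite{Edward}. Its poles are the \emph{resonances}. They are the points $\zeta\in Z$ for which the Dirichlet problem for $-\Delta u=\lambda u$ in $\Omega$ has a non-zero solution of the form $\sum_k a_ke^{-\kappa_kx}\varphi_k(y)$ in $P$. In particular, eigenvalues are counted as resonances. We write $m_\Omega(\zeta)\ge0$ for the algebraic multiplicity of $\zeta$ as a resonance, whose definition is recalled in Section \ref{sec_res}. The inverse resonance problem is to recover $\Omega$ from the function $m_\Omega$.

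This is the version for open systems of the question of Kac \cite{Kac}, which has a negative answer for closed drums \cite{GWW}. It was conjectured in \cite{OSTH} that the drums of \cite{GWW} are distinguished by the resonances of their exteriors. On the other hand, isospectral graphs may keep equal resonances after leads are attached \cite{BSS}.

On the half-line, the eigenvalues and resonances determine a compactly supported potential by Hadamard's factorization theorem, see \cite{Zworski}, \cite{BKW}, \cite{Korotyaev}. This was extended in \cite{IK} to rotationally symmetric manifolds with a cylindrical end. For domains in dimension $n\ge2$, the uniqueness results known to us concern special shapes. Balls, and unions of equal balls, are recognized by their resonances in odd dimensions \cite{HZ}, \cite{Christiansen_2008}. The result closest in spirit to ours is that of Zelditch \cite{Zelditch}, by which a mirror symmetric pair of convex analytic planar obstacles is determined by its resonances within this class. We refer to \cite{DH} for a survey. Much more is known when the scattering matrix is given instead of its poles, see \cite{IKL}.

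Our main result is as follows.

\begin{thm}
\label{thm_main}
Let $n=2$, and let $\Omega_1$, $\Omega_2$ be drums with pipe $P$ which coincide in some neighborhood of the mouth. If $m_{\Omega_1}=m_{\Omega_2}$, then $\Omega_2$ is equal to $\Omega_1$ or to the image of $\Omega_1$ under $(x,y)\mapsto(x,\pi-y)$. In particular, two drums with pipe $P$ which have flat mouths and the same resonances are congruent.
\end{thm}

\textbf{Remark 1.} Away from the mouth the drums are arbitrary. They may have holes, corners or fractal boundaries, and nothing is assumed about their billiards. For example, two non-congruent polygons have different resonances once pipes of the same width are attached at right angles to the interiors of two of their sides, wherever this is done.

\textbf{Remark 2.} We use the resonances on all sheets of $Z$, including the branch points, with their multiplicities. The neighborhood of the mouth may be arbitrarily small, and need not be known. We do not know whether this hypothesis can be dropped, and we make no claim about obstacles in the whole plane.

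To state the result in higher dimensions, we set $\psi_j=-\partial_\nu\varphi_j|_{\partial Y}$, where $\nu$ is the outer unit normal, and we introduce the \emph{rim} of $\Omega$,
\[
\Gamma=\{y\in\partial Y:\ (0,y)\in\overline{\Omega\cap(\R\times\partial Y)}\}.
\]
By (ii), it is a non-empty compact set. It is a single point when, for instance, a pipe with strictly convex cross section meets a flat wall obliquely.

\begin{thm}
\label{thm_main_2}
Let $n\ge3$, assume \eqref{eq_simple}, and let $\Omega_1$, $\Omega_2$ be drums with pipe $P$ which coincide in some neighborhood of the mouth. Assume that their rim is a single point $y_0$, and that $\psi_j(y_0)\ne0$ for all $j$. If $m_{\Omega_1}=m_{\Omega_2}$, then $\Omega_1=\Omega_2$.
\end{thm}

By unique continuation, no $\psi_j$ vanishes on an open subset of $\partial Y$. Thus the points $y_0$ allowed here form a residual subset of $\partial Y$.

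Both theorems rest on the recovery of the scattering matrix. We identify $\lambda\in\C\setminus[0,\infty)$ with the point of $Z$ above it at which $\Re\kappa_j>0$ for all $j$, and we call these points \emph{physical}. For such $\lambda$ and for each $j$, the Dirichlet problem for $-\Delta u=\lambda u$ in $\Omega$ has a unique solution of the form
\begin{equation}
\label{eq_S_def}
e^{\kappa_jx}\varphi_j(y)+\sum_k S_{jk}(\lambda)e^{-\kappa_kx}\varphi_k(y)\quad\text{in }P.
\end{equation}

\begin{thm}
\label{thm_S}
Let $n\ge2$, assume \eqref{eq_simple}, and let $\Omega_1$, $\Omega_2$ be drums with pipe $P$ which coincide in some neighborhood of the mouth. If $m_{\Omega_1}=m_{\Omega_2}$, then there are constants $s_j\in\{1,-1\}$ such that $S^{(2)}_{jk}=s_js_kS^{(1)}_{jk}$ for all $j,k$.
\end{thm}

We now outline the proofs. Resonances on the non-physical sheets are zeros of finite principal minors of $S$, a fact used in \cite{Christiansen_2002} to count them. Hence, for two drums with the same resonances, the quotient of corresponding minors is a holomorphic function on $Z$ without zeros. The difficulty is that $Z$ has infinite genus, so that Hadamard's theorem is not available, and that $S$ is not a small perturbation of a known matrix at high energies.

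We replace Hadamard's theorem by an argument in three steps. At energies $\lambda=-\tau^2$, $\tau\to+\infty$, the two scattering matrices are exponentially close, while the inverses of their finite sections grow subexponentially. The latter bound comes from the boundary observability of the heat equation on $Y$, a consequence of Carleman estimates. Next, the Phragm\'en--Lindel\"of principle shows that the logarithm of the modulus of the quotient is small on all sheets, except near the positive real axis. Finally, the maximum of its absolute value over the sheets is subharmonic across this axis, which forces it to vanish. Once the principal minors are known, an argument of Engel and Schneider \cite{ES} gives $S$ up to signs. We fix the signs by means of the maximum principle, and conclude by Schiffer's argument \cite{LP}.

Section \ref{sec_res} relates the resonances to the minors of $S$, and Section \ref{sec_est} contains the estimates at negative energies. Theorem \ref{thm_S} is proved in Section \ref{sec_S}, and Theorems \ref{thm_main} and \ref{thm_main_2} in Section \ref{sec_main}. Two classical estimates are proved in Appendix \ref{sec_app} in the form in which we need them.

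\section{Resonances and minors of the scattering matrix}
\label{sec_res}

A local coordinate on $Z$ is given by $\lambda$ when $\lambda\notin\{\mu_1,\mu_2,\dots\}$, and by $\kappa_j$ when $\lambda=\mu_j$. For a finite set $E$ of indices, let $\sigma_E$ be the automorphism of $Z$ which changes the signs of $\kappa_j$, $j\in E$. By \eqref{eq_simple}, continuation along a small loop around $\mu_j$ changes the sign of $\kappa_j$ only. Therefore $Z$ is connected.

Let $\Omega$ be a drum with pipe $P$. As $y$ is bounded on $\Omega$, the Poincar\'e inequality holds. We use the norm $\|\nabla u\|_{L^2}$ on $H^1_0(\Omega)$, and the dual norm $\|\cdot\|_{-1}$ on $H^{-1}(\Omega)$. All pairings are bilinear, and elements of $H^1_0(\Omega)$ are extended by zero to $\R^n$. Define $\gamma_j\in H^{-1}(\Omega)$ by
\[
\gamma_j(u)=\int_Yu(0,y)\varphi_j(y)\,dy .
\]
Since $u$ vanishes on $(0,\infty)\times\partial Y$, expanding it in the basis $\varphi_j$ gives
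\begin{equation}
\label{eq_trace}
\sum_j\mu_j^{1/2}|\gamma_j(u)|^2\le\int_P|\nabla u|^2 ,\quad u\in H^1_0(\Omega).
\end{equation}
Equality holds on the space $\mathcal H$ of those $u\in H^1_0(\Omega)$ which are harmonic in $P$. This space is the orthogonal complement of $H^1_0(P)$.

Put $K=\Omega\setminus P$, and define $A(\zeta):\mathcal H\to\mathcal H^*$, $\zeta\in Z$, by
\[
(A(\zeta)u)(v)=\int_K(\nabla u\cdot\nabla v-\lambda uv)+\sum_j\kappa_j\gamma_j(u)\gamma_j(v).
\]
This is the weak form of $-\Delta-\lambda$ on $K$, with the outgoing condition at the mouth. The family $A$ is holomorphic. Since $K$ is bounded and $\kappa_j\mu_j^{-1/2}\to1$, it differs by compact operators from the isomorphism given by $\int_\Omega\nabla u\cdot\nabla v$. So it is Fredholm of index zero. An element $u$ of its kernel, replaced in $P$ by $\sum\gamma_k(u)e^{-\kappa_kx}\varphi_k$, solves $-\Delta u=\lambda u$ in $\Omega$, and conversely. It follows that $A$ is invertible at the physical points, and $A^{-1}$ is meromorphic on $Z$.

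At a physical point, if $f\in L^2(K)$ or $f=\gamma_k$, then $A^{-1}f$ is the projection to $\mathcal H$ of $(-\Delta-\lambda)^{-1}f\in H^1_0(\Omega)$. This is seen by integrating by parts in $P$. Thus $A^{-1}$ continues the resolvent cut off to $K$. As the restriction $\mathcal H\to L^2(K)$ is injective, the resonances are the poles of $A^{-1}$.

The multiplicity $m_\Omega(\zeta_0)$ is the algebraic multiplicity of $\zeta_0$ as a zero of $A$, see \cite{GS} and \cite[Appendix C]{DZ}. Explicitly, if $Q$ has finite rank and $A(\zeta_0)+Q$ is invertible, then
\begin{equation}
\label{eq_mult}
m_\Omega(\zeta_0)=\ord_{\zeta_0}\det\big((A(\zeta)+Q)^{-1}A(\zeta)\big).
\end{equation}
By the multiplicativity of the determinant, the right hand side does not change if $Q$ is replaced by any holomorphic family $Q(\zeta)$ of bounded finite rank for which $A(\zeta_0)+Q(\zeta_0)$ is invertible.

Let $N_{jk}=\gamma_j(A^{-1}\gamma_k)=N_{kj}$. At a physical point we have
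\begin{equation}
\label{eq_N}
N_{jk}(\lambda)=\gamma_j\big((-\Delta-\lambda)^{-1}\gamma_k\big),
\end{equation}
and the solution \eqref{eq_S_def} is $2\kappa_j(-\Delta-\lambda)^{-1}\gamma_j+2\sinh(\kappa_jx)\varphi_j1_P$. Hence
\begin{equation}
\label{eq_S}
S_{jk}=2\kappa_jN_{jk}-\delta_{jk},
\end{equation}
and this formula continues $S_{jk}$ meromorphically to $Z$. We shall also use the symmetric matrix $\Theta$ and the minors $D_E$ given by
\begin{equation}
\label{eq_Theta}
\Theta_{jk}=2\kappa_kS_{jk},\qquad D_E=\det(-S_{jk})_{j,k\in E}=\frac{\det\Theta_E}{\prod_{j\in E}(-2\kappa_j)} .
\end{equation}
Here $\Theta_E=(\Theta_{jk})_{j,k\in E}$ and $D_\emptyset=1$.

\begin{prop}
\label{prop_minors}
For finite sets $E,E'$, with symmetric difference $E\triangle E'$, we have
\begin{gather}
\ord_\zeta D_E=m_\Omega(\sigma_E\zeta)-m_\Omega(\zeta),\label{eq_div}\\
D_{E\triangle E'}(\zeta)=D_{E'}(\zeta)D_E(\sigma_{E'}\zeta).\label{eq_cocycle}
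\end{gather}
\end{prop}

\begin{proof}
We have $A(\sigma_E\zeta)=A(\zeta)-2\sum_{j\in E}\kappa_j\gamma_j\otimes\gamma_j$. By \eqref{eq_S}, it follows that
\[
D_E(\zeta)=\det\big(A(\zeta)^{-1}A(\sigma_E\zeta)\big),
\]
which gives \eqref{eq_cocycle}. With $Q$ as in \eqref{eq_mult}, we may write near $\zeta_0$,
\[
D_E(\zeta)=\frac{\det\big((A(\zeta)+Q)^{-1}A(\sigma_E\zeta)\big)}{\det\big((A(\zeta)+Q)^{-1}A(\zeta)\big)} .
\]
The invertible family $A(\zeta)+Q$ is a finite rank perturbation of both $A(\zeta)$ and $A(\sigma_E\zeta)$, so \eqref{eq_div} follows from \eqref{eq_mult}.
\end{proof}

The physical points are $\lambda=-\tau^2$, $\Re\tau>0$. For $t>0$ we have $|t+\tau^2|=|\tau||t/\tau+\tau|\ge t\Re\tau/|\tau|$. The spectral theorem, \eqref{eq_trace} and \eqref{eq_N} therefore give
\begin{equation}
\label{eq_upper}
|N_{jk}(-\tau^2)|\le\mu_1^{-1/2}\frac{|\tau|}{\Re\tau},\quad\Re\tau>0 .
\end{equation}

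\section{Estimates at large negative energies}
\label{sec_est}

In this section $\lambda=-\tau^2$, with $\tau$ real and large. We write
\[
G_\tau=(-\Delta+\tau^2)^{-1}:H^{-1}(\Omega)\to H^1_0(\Omega),\qquad \|v\|_\tau^2=\|\nabla v\|^2_{L^2}+\tau^2\|v\|^2_{L^2}.
\]
The operator $G_\tau$ is symmetric and has norm at most one. For real $f$ and real $v\neq0$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{eq_var}
f(G_\tau f)\ge f(v)^2/\|v\|_\tau^2 .
\end{equation}
Let $I(\Lambda)=\{j:\mu_j\le\Lambda\}$. By Weyl's law, $|I(\Lambda)|\le C\Lambda^{(n-1)/2}$. For $j\in I(\tau^{1/2})$ we have $\tau\le\kappa_j\le2\tau$.

We first show that $\Theta$ is essentially a Gram matrix. Let $\chi\in C^\infty(\R,[0,1])$ vanish for $x\le-2\delta$ and be equal to one for $x\ge-\delta$. Define $b_j\in H^{-1}(\Omega)$ by
\[
b_j(v)=\int_{-2\delta}^0\int_{\partial Y}\chi(x)e^{\kappa_jx}\psi_j(y)v(x,y)\,dS(y)\,dx .
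\]
When $n=2$, $dS$ is the counting measure on $\{0,\pi\}$. By elliptic regularity on $Y$,
\begin{equation}
\label{eq_psi}
\Big\|\sum_{j\in I(\Lambda)}c_j\psi_j\Big\|_{H^{1/2}(\partial Y)}\le C\Lambda|c|,\qquad |c|^2=\sum|c_j|^2 .
\end{equation}
In particular, $\|b_j\|_{-1}\le C\mu_j$ by the trace theorem.

\begin{lem}
\label{lem_gram}
Uniformly for $j,k\in I(\tau^{1/2})$, we have
\[
\Theta_{jk}(-\tau^2)=b_j(G_\tau b_k)+\mathcal O(\tau^2e^{-\delta\tau}).
\]
\end{lem}

\begin{proof}
Let $w_k=\chi(x)e^{-\kappa_k|x|}\varphi_k(y)$ in $\R\times Y$, and $w_k=0$ elsewhere. Then $w_k\in H^1_0(\Omega)$. Since $[0,\infty)\times\partial Y$ lies outside $\Omega$, we have in $\Omega$
\[
(-\Delta+\tau^2)w_k=2\kappa_k\gamma_k-f_k,\qquad f_k=b_k+r_k,
\]
where $r_k=(\chi''+2\kappa_k\chi')e^{\kappa_kx}\varphi_k$ in $\R\times Y$ and $r_k=0$ elsewhere. Thus $2\kappa_kG_\tau\gamma_k=w_k+G_\tau f_k$. Using this identity for both $k$ and $j$, and the symmetry of $G_\tau$, we get
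\[
4\kappa_j\kappa_kN_{jk}=2\kappa_j\delta_{jk}+f_k(2\kappa_jG_\tau\gamma_j)=2\kappa_j\delta_{jk}+f_k(w_j)+f_k(G_\tau f_j).
\]
Here $b_k(w_j)=0$, so that $\Theta_{jk}=r_k(w_j)+f_j(G_\tau f_k)$. It remains to note that $\|r_k\|_{L^2}\le C\tau e^{-\delta\tau}$ and $\|w_j\|_{L^2}\le C$.
\end{proof}

To bound this Gram matrix from below, we use the following result of Lebeau and Robbiano \cite{LR}, see also \cite{FI}, and \cite{FR} for the case of an interval.

\begin{prop}
\label{prop_obs}
Let $W\subset\partial Y$ be open and non-empty. There is $C>0$ such that for all $f\in L^2(Y)$,
\[
\|e^{\Delta_Y}f\|_{L^2(Y)}^2\le C\int_0^1\|\partial_\nu e^{t\Delta_Y}f\|^2_{L^2(W)}\,dt .
\]
\end{prop}

\begin{lem}
\label{lem_obs}
Let $W\subset\partial Y$ be open and non-empty. There is $C>0$ such that for each $\Lambda\ge1$ and each $c=(c_j)_{j\in I(\Lambda)}$, there is an integer $0\le a\le C\Lambda$ with
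\[
\Big\|\sum_{j\in I(\Lambda)}c_j\mu_j^a\psi_j\Big\|_{L^2(W)}\ge e^{-C\Lambda}|c| .
\]
\end{lem}

\begin{proof}
Apply Proposition \ref{prop_obs} to $f=\sum c_j\varphi_j$, and replace $e^{-t\mu_j}$ by its Taylor polynomial of degree $L-1$. The error is at most $\Lambda^L/L!$, so by \eqref{eq_psi},
\[
e^{-\Lambda}|c|\le C\max_{0\le a<L}\Big\|\sum c_j\mu_j^a\psi_j\Big\|_{L^2(W)}+C\Lambda\frac{\Lambda^L}{L!}|c| .
\]
Take $L=\lceil C_1\Lambda\rceil$ with $C_1\ge e^2$. Then $\Lambda^L/L!\le(e\Lambda/L)^L\le e^{-C_1\Lambda}$, and the last term is absorbed into the left hand side when $C_1$ is large.
\end{proof}

\begin{prop}
\label{prop_lower}
For each $\eps>0$ there is $\tau_\eps$ such that for $\tau\ge\tau_\eps$ and all real $c_j$,
\[
\sum_{j,k\in I(\tau^{1/2})}\Theta_{jk}(-\tau^2)c_jc_k\ge e^{-\eps\tau}|c|^2 .
\]
\end{prop}

\begin{proof}
Let $0<\eps<\delta/10$ and $\Lambda=\tau^{1/2}$. Constants in this proof may depend on $\eps$. By (ii), there is a point $(x_*,y_*)\in\Omega$ with $-\eps<x_*<0$, $y_*\in\partial Y$. Choose non-negative functions $\theta\in C_0^\infty((-\eps,0))$ and $\eta\in C_0^\infty(\R^{n-1})$ such that $\supp\theta\times\supp\eta\subset\Omega$, $\int\theta=1$, and $\eta=1$ on an open set $W\subset\partial Y$ containing $y_*$. We take $\theta$ in the Gevrey class of order two, so that $|\theta^{(l)}|\le C^{l+1}l^{2l}$ for all $l$.

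Let $c\ne0$, $b=\sum c_jb_j$, and $\tilde c_j=c_j\int\theta(x)e^{\kappa_jx}dx$. Then $|\tilde c|\ge e^{-2\eps\tau}|c|$. Lemma \ref{lem_obs} provides $a\le C\Lambda$ such that $q=\sum\tilde c_j\mu_j^a\psi_j$ satisfies $\|q\|_{L^2(W)}\ge e^{-C\Lambda}|\tilde c|$. By \eqref{eq_psi}, $q$ is the trace of a real function $\tilde q\in H^1(\R^{n-1})$ of norm at most $C\Lambda^{a+1}|\tilde c|$. Put
\[
v(x,y)=\big((\partial_x^2-\tau^2)^a\theta\big)(x)\,\eta(y)\tilde q(y)\in H^1_0(\Omega).
\]
The bounds on $\theta$ give $\|v\|_\tau\le\tau^{C\Lambda}|\tilde c|$. Integrating by parts in $x$ and using that $\kappa_j^2-\tau^2=\mu_j$, we find
\[
b(v)=\int_{\partial Y}\eta q^2\,dS\ge e^{-2C\Lambda}|\tilde c|^2 .
\]
Thus \eqref{eq_var} yields $b(G_\tau b)\ge\tau^{-C\sqrt\tau}e^{-4\eps\tau}|c|^2$. By Lemma \ref{lem_gram}, the sum in the proposition differs from $b(G_\tau b)$ by $\mathcal O(e^{-\delta\tau/2})|c|^2$. It is therefore at least $e^{-5\eps\tau}|c|^2$ for large $\tau$. Since $\eps$ is arbitrarily small, the proof is complete.
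\end{proof}

We next compare two drums.

\begin{prop}
\label{prop_compare}
Let $\Omega_1$, $\Omega_2$ be drums with pipe $P$ which coincide in an open neighborhood $U$ of the mouth, and let $F_E=D_E^{(1)}/D_E^{(2)}$. There are $c_0>0$ and $\tau_0\ge4$ such that for $\tau\ge\tau_0$, $j,k\in I(\tau^{1/2})$ and $E\subset I(\tau^{1/2})$,
\begin{gather}
|\Theta^{(1)}_{jk}(-\tau^2)-\Theta^{(2)}_{jk}(-\tau^2)|\le e^{-3c_0\tau},\label{eq_close}\\
|F_E(-\tau^2)-1|\le e^{-c_0\tau}\le\tfrac12,\qquad |D_E^{(i)}(-\tau^2)|\ge e^{-\tau^n},\quad i=1,2 .\label{eq_F_close}
\end{gather}
\end{prop}

\begin{proof}
Let $\omega\in C_0^\infty(U)$ be equal to one near the mouth, and let $u=G^{(1)}_\tau\gamma_k$. Then $\omega u\in H^1_0(\Omega_2)$ and $(-\Delta+\tau^2)(\omega u)=\gamma_k+[-\Delta,\omega]u$ in $\Omega_2$. Hence
\[
N^{(1)}_{jk}-N^{(2)}_{jk}=\gamma_j\big(G^{(2)}_\tau[-\Delta,\omega]u\big).
\]
By Lemma \ref{lem_agmon} and \eqref{eq_trace}, this is $\mathcal O(e^{-c\tau})$ for some $c>0$, uniformly in $j,k$. We obtain \eqref{eq_close}.

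By Proposition \ref{prop_lower} with $\eps=c_0$, the matrix $B=(\Theta_E^{(2)})^{-1}(\Theta_E^{(1)}-\Theta_E^{(2)})$ has norm at most $|E|e^{-2c_0\tau}$. We have $F_E=\det(1+B)$, so $|F_E-1|\le e^{|E|\|B\|}-1$. The same proposition with $\eps=1$ gives $|D_E^{(i)}|\ge(e^{-\tau}/(4\tau))^{|E|}$. Since $|E|\le C\tau^{(n-1)/4}$, the bounds \eqref{eq_F_close} follow for large $\tau$.
\end{proof}

\section{Proof of Theorem \ref{thm_S}}
\label{sec_S}

Let $\Omega_1$, $\Omega_2$ be as in Theorem \ref{thm_S}. By \eqref{eq_div}, $F_E$ is holomorphic on $Z$ and has no zeros. Thus $h_E=\log|F_E|$ is harmonic on $Z$, and by \eqref{eq_cocycle},
\begin{equation}
\label{eq_h}
h_E(\sigma_{E'}\zeta)=h_{E\triangle E'}(\zeta)-h_{E'}(\zeta).
\end{equation}
This identity reduces bounds on the other sheets to bounds at physical points, provided that their dependence on $E$ is controlled.

\begin{prop}
\label{prop_decay}
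There are $C,p,c>0$ such that for all $\Lambda\ge\tau_0^{1/2}$ and $E\subset I(\Lambda)$,
\[
|h_E(-\tau^2)|\le C(\Lambda+|\tau|)^p\,\frac{e^{-c\Re\tau}}{(\Re\tau)^2},\quad\Re\tau>0 .
\]
\end{prop}

\begin{proof}
The constants $C,p$ below may increase from line to line, but do not depend on $E$, $\Lambda$, $\tau$ or $\alpha$. Let $J=|E|\ge1$ and $t=\Lambda^2$, so that \eqref{eq_F_close} holds for real $\tau\ge t$.

We begin with a polynomial bound. By \eqref{eq_S} and \eqref{eq_upper}, $|S^{(i)}_{jk}|\le C_2|\Lambda+\tau|^2/\Re\tau$ for $j,k\in E$, with $C_2$ depending only on $Y$. Hence, for $0<\alpha\le1/2$, the holomorphic functions
\[
g_i(\tau)=\Big(\frac{\alpha}{C_2J(\Lambda+\tau)^2}\Big)^JD_E^{(i)}(-\tau^2),\quad i=1,2,
\]
are bounded by one in the half-plane $\Re\tau>\alpha$. They have the same zeros. Let $\mathcal B$ be the Blaschke product of these zeros in this half-plane. The functions $p_i=-\log|g_i/\mathcal B|$ are harmonic and non-negative, and $h_E(-\tau^2)=p_2(\tau)-p_1(\tau)$. By \eqref{eq_F_close},
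\[
p_i(t)\le-\log|g_i(t)|\le\Lambda^{2n}+J\log(CJ\Lambda^4/\alpha)\le C\Lambda^p/\alpha .
\]
Harnack's inequality for the half-plane gives
\[
p_i(\tau)\le\frac{(|\tau|+t)^2}{(\Re\tau-\alpha)(t-\alpha)}\,p_i(t).
\]
Choosing $\alpha=\frac12\min(1,\Re\tau)$, we obtain
\begin{equation}
\label{eq_poly}
|h_E(-\tau^2)|\le\frac{C(\Lambda+|\tau|)^p}{\min(1,\Re\tau)^2},\quad\Re\tau>0 .
\end{equation}
This proves the proposition for $\Re\tau\le1$.

Let $\ell(\tau)$ be the holomorphic logarithm of $F_E(-\tau^2)$ in $\Re\tau>0$ which tends to zero as $\tau\to+\infty$. By \eqref{eq_F_close}, $|\ell(\tau)|\le2e^{-c_0\tau}$ for real $\tau\ge t$. The interior gradient estimate for the harmonic function $\Re\ell$ and \eqref{eq_poly} give $|\ell'(\tau)|\le C(\Lambda+|\tau|)^p$ for $\Re\tau\ge1$. Integrating along the segment from $t$ to $\tau$, we get $|\ell(\tau)|\le C|\Lambda+\tau|^p$ for $\Re\tau\ge1$. With this value of $p$, the function
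\[
\Phi(\tau)=e^{c_0\tau}(\Lambda+\tau)^{-p}\ell(\tau)
\]
is of exponential type in $\Re\tau\ge1$. It is bounded on $[1,\infty)$, and it is bounded by $C$ on the line $\Re\tau=1$. By the Phragm\'en--Lindel\"of principle in the two quadrants, $\Phi$ is bounded in $\Re\tau\ge1$. By the same principle in the half-plane, $|\Phi|\le C$ there. This gives the claim for $\Re\tau\ge1$, with $c=c_0/2$.
\end{proof}

\begin{prop}
\label{prop_liouville}
For every finite set $E$, we have $F_E=1$ on $Z$.
\end{prop}

\begin{proof}
Fix $E$, and let $r$ be so large that $r^2\ge\tau_0^{1/2}$ and $r^2>\mu_j$ for $j\in E$. For $\tau\in\C$, $|\tau|<r$, set
\[
v_r(\tau)=\max\{|h_E(\zeta)|:\ \lambda(\zeta)=-\tau^2,\ \Re\kappa_j(\zeta)>0\text{ whenever }\mu_j\ge r^2\}.
\]
The roots $\kappa_j$ with $\mu_j\ge r^2$ are here single-valued holomorphic functions of $\tau$, and the maximum is taken over all choices of the finitely many remaining roots. Thus $v_r$ is continuous and even. Away from the points $\pm i\mu_j^{1/2}$, it is locally the maximum of the absolute values of finitely many harmonic functions. So it is subharmonic there, and by continuity it is subharmonic in the whole disc $|\tau|<r$.

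If $\Re\tau\ne0$, each point $\zeta$ in the definition of $v_r(\tau)$ is the image of the physical point $-\tau^2$ under $\sigma_{E'}$, for some $E'\subset I(r^2)$. By \eqref{eq_h} and Proposition \ref{prop_decay},
\begin{equation}
\label{eq_v}
v_r(\tau)\le Cr^{2p}|\Re\tau|^{-2}e^{-c|\Re\tau|},
\end{equation}
with constants independent of $r$. Lemma \ref{lem_domar} then shows that
\begin{equation}
\label{eq_v_2}
v_r(\tau)\le Cr^{2p},\quad|\tau|\le r-2 .
\end{equation}

For large $r$, consider the rectangle $|\Re\tau|\le\sqrt r$, $|\Im\tau|\le r/2$. We use \eqref{eq_v} on its vertical sides, and \eqref{eq_v_2} together with $\cos1>1/2$ on its horizontal sides. This gives
\[
v_r(\tau)\le Cr^{2p}\bigg(e^{-c\sqrt r}+\frac{2\cos(\Re\tau/\sqrt r)\cosh(\Im\tau/\sqrt r)}{\cosh(\sqrt r/2)}\bigg)
\]
on the boundary of the rectangle. The right hand side is harmonic, so the inequality holds inside as well. Hence $v_r(\tau)\to0$ as $r\to\infty$, for each fixed $\tau$.

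Any given $\zeta\in Z$, with $\lambda(\zeta)=-\tau^2$, satisfies $|h_E(\zeta)|\le v_r(\tau)$ for all large $r$. Therefore $h_E=0$. As $Z$ is connected, $F_E$ is constant, and the constant is one by \eqref{eq_F_close}.
\end{proof}

By \eqref{eq_Theta}, the symmetric matrices $\Theta^{(1)}$ and $\Theta^{(2)}$ have the same finite principal minors. Their entries belong to the integral domain of holomorphic functions on $\C\setminus[0,\infty)$. We finish with the argument of \cite{ES}. The minors of orders one and two show that the diagonals agree, and that $\Theta^{(2)}_{jk}=s_{jk}\Theta^{(1)}_{jk}$ with constants $s_{jk}=s_{kj}=\pm1$. Join $j\ne k$ by an edge when $\Theta_{jk}^{(1)}\not\equiv0$.

Let $E$ be the set of vertices of a cycle without chords in this graph. In the expansion of $\det\Theta_E^{(i)}$, the permutations made of fixed points and transpositions give terms independent of $i$. The only other non-zero terms come from the two orientations of the cycle. Their sum is $2(-1)^{|E|-1}$ times the product of the entries along the cycle. Hence the product of the $s_{jk}$ along the cycle is one. A cycle with a chord splits into two shorter cycles, so by induction the same is true for all cycles.

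Choose a vertex in each component of the graph, and let $s_j$ be the product of the signs along any path from this vertex to $j$. Then $s_{jk}=s_js_k$ on all edges. Thus $\Theta^{(2)}_{jk}=s_js_k\Theta^{(1)}_{jk}$ for all $j,k$, and Theorem \ref{thm_S} follows.

\section{Proofs of Theorems \ref{thm_main} and \ref{thm_main_2}}
\label{sec_main}

The signs $s_j$ will be found by showing that certain pairs of modes are coupled by the mouth itself.

\begin{lem}
\label{lem_sign}
Let $\Omega$ be a drum with pipe $P$. Assume that $\psi_j\psi_k$ is positive everywhere on the rim $\Gamma$, or negative everywhere on $\Gamma$. Then for each $\eps>0$ we have $|\Theta_{jk}(-\tau^2)|\ge e^{-\eps\tau}$ for all large $\tau>0$.
\end{lem}

\begin{proof}
Changing the sign of $\varphi_k$ in this proof if necessary, we assume that $\psi_j\psi_k>0$ on $\Gamma$. For small $\beta>0$, the open sets
\[
W_\pm=\{y\in\partial Y:\ \pm\psi_j(y)>\beta,\ \pm\psi_k(y)>\beta\}
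\]
cover $\Gamma$, and they have disjoint closures. By the definition of $\Gamma$ and compactness, there is $0<\delta'<\delta$ such that all points of $\Omega\cap((-\delta',0)\times\partial Y)$ have $y\in W_+\cup W_-$. For $l=j,k$, put
\[
b_l^\pm(v)=\int_{-\delta'}^0\int_{W_\pm}e^{\kappa_lx}|\psi_l(y)|v(x,y)\,dS(y)\,dx .
\]
Testing against $v\in C_0^\infty(\Omega)$, we see that $\|b_l-b_l^++b_l^-\|_{-1}\le Ce^{-\delta'\tau}$. The supports of $b_j^\pm$ and $b_k^\mp$ are at a positive distance from each other. So $b_j^\pm(G_\tau b_k^\mp)$ is exponentially small, by Lemma \ref{lem_agmon} and the trace theorem. Lemma \ref{lem_gram} now gives
\begin{equation}
\label{eq_pm}
\Theta_{jk}(-\tau^2)=b_j^+(G_\tau b_k^+)+b_j^-(G_\tau b_k^-)+\mathcal O(e^{-c\tau})
\end{equation}
for some $c>0$.

Let $0<\eps<\min(\delta',c/5)$, and let $\rho_\pm\in H^{-1}(\Omega)$ be the surface measure on $(-\eps,0)\times W_\pm$. Then $b_l^\pm\ge\beta e^{-2\eps\tau}\rho_\pm$. By the weak maximum principle $G_\tau$ preserves positivity, and hence
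\[
b_j^\pm(G_\tau b_k^\pm)\ge\beta^2e^{-4\eps\tau}\rho_\pm(G_\tau\rho_\pm)\ge0 .
\]
By (ii), at least one of $\rho_+$, $\rho_-$ is non-zero in $H^{-1}(\Omega)$. For this one, \eqref{eq_var} with a fixed test function gives $\rho_\pm(G_\tau\rho_\pm)\ge c_\eps\tau^{-2}$, $c_\eps>0$. It follows from \eqref{eq_pm} that $\Theta_{jk}(-\tau^2)\ge e^{-5\eps\tau}$ for large $\tau$, which proves the lemma.
\end{proof}

The last step is a version of Schiffer's uniqueness proof for obstacles, see \cite{LP}.

\begin{lem}
\label{lem_schiffer}
Let $\Omega_1$, $\Omega_2$ be drums with pipe $P$. If $S^{(1)}_{1k}(-1)=S^{(2)}_{1k}(-1)$ for all $k$, then $\Omega_1=\Omega_2$.
\end{lem}

\begin{proof}
Let $u_i\in H^1_0(\Omega_i)$ solve $(-\Delta+1)u_i=\gamma_1$. As $\gamma_1$ is a non-zero positive measure and $\Omega_i$ is connected, the strong maximum principle gives $u_i>0$ in $\Omega_i$. In $P$ we have $u_i=\sum_kN^{(i)}_{1k}(-1)e^{-\kappa_kx}\varphi_k$, so $u_1=u_2$ in $P$ by \eqref{eq_S}. Let $O$ be the component of $\Omega_1\cap\Omega_2$ containing $P$. Since $(-\Delta+1)(u_1-u_2)=0$ in $O$, we get $u_1=u_2$ in $O$ by analyticity.

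Suppose that $z\in\Omega_1\cap\partial O$. Then $z\in\partial\Omega_2$. The point $z$ is not in the mouth, because $\{0\}\times Y\subset O$ and $\{0\}\times\partial Y$ does not meet $\Omega_1$. Hence $u_1$ is continuous and positive at $z$. On the other hand, $u_2$ tends to zero at $z$, since $z$ is a regular boundary point of $\Omega_2$, see \cite[Section 8.10]{GT}. This contradicts the equality $u_1=u_2$ in $O$. So $O$ is relatively closed in $\Omega_1$, and $O=\Omega_1$. In the same way, $O=\Omega_2$.
\end{proof}

Let now $\Omega_1$, $\Omega_2$ be as in Theorem \ref{thm_main} or Theorem \ref{thm_main_2}, and let $s_j$ be given by Theorem \ref{thm_S}. We may assume that $s_1=1$. If $s_j\ne s_k$, then by \eqref{eq_close},
\[
2|\Theta^{(1)}_{jk}(-\tau^2)|=|\Theta^{(1)}_{jk}(-\tau^2)-\Theta^{(2)}_{jk}(-\tau^2)|\le e^{-3c_0\tau}
\]
for large $\tau$. In view of Lemma \ref{lem_sign}, we conclude that
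\begin{equation}
\label{eq_signs}
s_j=s_k\quad\text{if}\quad\psi_j\psi_k>0\text{ on }\Gamma\quad\text{or}\quad\psi_j\psi_k<0\text{ on }\Gamma .
\end{equation}

Under the assumptions of Theorem \ref{thm_main_2}, \eqref{eq_signs} applies to all $j,k$. Hence $S^{(1)}=S^{(2)}$, and Lemma \ref{lem_schiffer} proves Theorem \ref{thm_main_2}.

When $n=2$, we have $\psi_j(0)=j\sqrt{2/\pi}$ and $\psi_j(\pi)=(-1)^{j+1}j\sqrt{2/\pi}$. So $\psi_j\psi_k>0$ on all of $\partial Y$ when $j-k$ is even. By \eqref{eq_signs}, either $s_j=1$ for all $j$, or $s_j=(-1)^{j+1}$ for all $j$. In the first case $\Omega_1=\Omega_2$ by Lemma \ref{lem_schiffer}. In the second case, let $\Omega_1'$ be the image of $\Omega_1$ under $(x,y)\mapsto(x,\pi-y)$. Since $\varphi_j(\pi-y)=(-1)^{j+1}\varphi_j(y)$, the scattering matrix of $\Omega_1'$ is $(-1)^{j+k}S^{(1)}_{jk}=S^{(2)}_{jk}$. Lemma \ref{lem_schiffer} gives $\Omega_1'=\Omega_2$, and Theorem \ref{thm_main} is proved.

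\appendix

\section{Two auxiliary estimates}
\label{sec_app}

The first estimate is of Agmon type \cite{Agmon}.

\begin{lem}
\label{lem_agmon}
Let $\Omega$ be a drum with pipe $P$, let $X\subset\R^n$ be closed, and let $f\in H^{-1}(\Omega)$ be real and vanish in $\Omega\setminus X$. Then for $d>0$ and $\tau\ge1$,
\[
\|G_\tau f\|_{H^1(\{\dist(\cdot,X)>d\})}\le Ce^{-d\tau/4}\|f\|_{-1}.
\]
\end{lem}

\begin{proof}
Let $u=G_\tau f$ and $\phi=\frac\tau2\min\big((\dist(\cdot,X)-\frac d2)_+,\frac d2\big)$. Then $|\nabla\phi|\le\tau/2$, $\phi=0$ near $X$, and $\phi=d\tau/4$ where $\dist(\cdot,X)>d$. Testing the equation for $u$ against $e^{2\phi}u$, we get
\[
\|\nabla(e^\phi u)\|_{L^2}^2+\int_\Omega(\tau^2-|\nabla\phi|^2)e^{2\phi}u^2=f(e^{2\phi}u)=f(e^\phi u).
\]
Hence $\|e^\phi u\|_\tau\le\frac43\|f\|_{-1}$, and the claim follows.
\end{proof}

The second estimate is a special case of the Levinson--Sj\"oberg theorem, in the form due to Domar \cite{Domar}.

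\begin{lem}
\label{lem_domar}
Let $v\ge0$ be continuous and subharmonic near the disc $|\tau-\tau_1|\le1$, and assume that $v(\tau)\le M|\Re\tau|^{-2}$ in this disc. Then $v(\tau_1)\le CM$, with an absolute constant $C$.
\end{lem}

\begin{proof}
Let $z$ be a point at which $(1-|\tau-\tau_1|)^2v(\tau)$ attains its maximum over the disc. We may assume that the maximum is positive. Put $d=1-|z-\tau_1|$. On the disc $|\tau-z|\le d/2$ we have $v\le4v(z)$, and therefore
\[
v(\tau)\le(4v(z))^{3/4}M^{1/4}|\Re\tau|^{-1/2}.
\]
Averaging over this disc gives $v(z)\le Cv(z)^{3/4}M^{1/4}d^{-1/2}$. Thus $v(\tau_1)\le d^2v(z)\le C^4M$.
\end{proof}

\end{document}
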